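\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Announce}[3]{\medskip\par\noindent{\bf #1 \ref{#2}.} {\it #3}\par\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\hd}{\operatorname{hd}_{\Q}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Hull}{\operatorname{Hull}}

\title{Coarse Embeddings of Amenable Groups in\\ CAT(0) Spaces and Products of Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
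We show that a finitely generated amenable group of rational homological dimension $n$ which coarsely embeds in an $n$--dimensional CAT(0) space is virtually abelian. As an application, we find the least number of trees whose product coarsely contains a given finitely generated elementary amenable group of finite Hirsch length $h$. It is $h$ if the group is virtually abelian and $h+1$ otherwise. In particular, neither the Heisenberg group nor Sol coarsely embeds in a product of three trees. For Sol, this was left open by Mackay--Sisto even for quasi-isometric embeddings. We also show that every coarse embedding of $\Z^n$ in an $n$--dimensional CAT(0) cube complex is a quasi-isometric embedding.
\end{abstract}

\section{Introduction}

This article concerns the least dimension of a CAT(0) space in which a given amenable group can be coarsely embedded. We compute this dimension for every finitely generated elementary amenable group of finite Hirsch length. When the target is a cube complex, we also describe the embeddings which exist in the borderline case.

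A coarse embedding is a map which keeps nearby points nearby and distant points distant, with no requirement on the rates involved. Quasi-isometric embeddings and inclusions of finitely generated subgroups are examples. Since distances may be distorted arbitrarily, few invariants obstruct coarse embeddings. One which does is asymptotic dimension.

Dranishnikov proved that a finitely generated group of asymptotic dimension $n$ coarsely embeds in a product of $n+1$ trees \cite{Dra}. At least $n$ trees are needed, and the problem is to decide between these two values. The smaller one is correct for $\Z^n$, for hyperbolic groups \cite{BL, BDS} and for fundamental groups of closed graph manifolds \cite{HuSi}. In all of these cases the embedding can be taken to be quasi-isometric.

Less is known for solvable groups. Pauls showed that a non-abelian simply connected nilpotent Lie group has no quasi-isometric embedding in a CAT(0) space \cite{Pau}, but this says nothing about coarse embeddings. Mackay--Sisto tabulate the number of trees needed to embed each $3$--dimensional geometry quasi-isometrically. The only one of the eight geometries for which they leave this number undetermined is Sol, where it is $3$ or $4$ \cite[Section 5]{MS}. The rational cohomological dimension of an amenable group is a lower bound for that of any group in which it coarsely embeds \cite{Sha, Sau}. This detects the extra tree for groups such as the lamplighter group. It does not do so for polycyclic groups or for the Baumslag--Solitar groups $BS(1,m)$, whose rational cohomological dimension equals their Hirsch length. Further obstructions, for targets having a factor of slow growth, are given by Hume--Mackay--Tessera \cite{HMT}.

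We prove that an amenable group which is not virtually abelian always needs one dimension more than its rational homological dimension $\hd(G)$. This holds for arbitrary complete CAT(0) targets, with dimension meaning Kleiner's geometric dimension. The target need not be locally compact, and no group action on it is assumed.

\Announce{Theorem}{main_theorem}{Let $G$ be a finitely generated amenable group with $\hd(G)=n$, where $1\le n<\infty$. Suppose $G$ coarsely embeds in a complete CAT(0) space $X$. Then $\dim X\ge n$, and if $\dim X=n$ then $G$ is virtually $\Z^n$.}

Amenability cannot be dropped, as a free group embeds in a tree. For elementary amenable groups the bound matches Dranishnikov's, and we obtain an exact formula.

\Announce{Corollary}{hirsch_corollary}{Let $G$ be a finitely generated elementary amenable group of Hirsch length $h$, where $1\le h<\infty$. The least dimension of a complete CAT(0) space in which $G$ coarsely embeds is $h$ if $G$ is virtually abelian, and is $h+1$ otherwise. In both cases this dimension is attained by a product of trees.}

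For instance, the Heisenberg group and Sol do not coarsely embed in any $3$--dimensional CAT(0) cube complex or Euclidean building, and $BS(1,2)$ does not coarsely embed in any CAT(0) square complex. It also follows that the missing entry for Sol in the table of Mackay--Sisto is $4$ (Corollary \ref{sol_corollary}).

The proof of Theorem \ref{main_theorem} has two steps. In the first, we push top-dimensional cycles of $G$ into $X$ and consider their support sets, following the approach to quasiflats of Bestvina--Kleiner--Sageev \cite{BKS} and Huang \cite{Hua}. This yields a subset of $X$ close to the image of $G$ which is \textit{extendible}, meaning that every geodesic segment ending in the subset can be prolonged forever inside it. The subset is also \textit{uniformly packed}, which is a uniform form of local compactness. The second step does not involve dimension:

\Announce{Theorem}{splitting_theorem}{Let $G$ be a finitely generated amenable group and $f\colon G\to X$ a coarse embedding in a CAT(0) space. If $f(G)$ is at finite Hausdorff distance from a uniformly packed extendible subset of $X$, then $G$ is virtually abelian.}

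Flowing an extendible set away from a basepoint never decreases distances. On a F{\o}lner set there is no room for most distances to increase, so in a limit the flow lines become parallel and a Euclidean factor splits off. We then repeat the argument in the complementary factor. The counting is modeled on the classical fact that a self-map of a compact metric space which does not decrease distances is an isometry \cite{FH}. Theorem \ref{splitting_theorem} is a non-equivariant relative of the flatness theorems for amenable groups, foliations and equivalence relations due to Avez \cite{Ave}, Zimmer \cite{Zim}, Adams--Ballmann \cite{AB} and Anderegg--Henry \cite{AH}.

Finally, we look at the embeddings which Theorem \ref{main_theorem} permits. Huang proved that an $n$--quasiflat in an $n$--dimensional CAT(0) cube complex is at finite Hausdorff distance from a finite union of orthants \cite{Hua}. Top-dimensional quasiflats are central to the recent study of quasi-isometric embeddings of right-angled Artin groups \cite{BBP1, BBP2}, while the corresponding problem for coarse embeddings is much less understood (see \cite{BGT} and \cite[Problem 4]{HaSi}). We show that a top-dimensional coarse flat is automatically a quasiflat. A \textit{box} is a convex subcomplex which is a product of $n$ intervals, possibly unbounded.

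\Announce{Theorem}{flat_theorem}{Let $X$ be an $n$--dimensional CAT(0) cube complex. Every coarse embedding $f\colon\Z^n\to X$ is a quasi-isometric embedding, and its image is at finite Hausdorff distance from a finite union of boxes.}

In particular, Huang's theorem holds for coarse embeddings. Our proof does not use his theorem. It counts hyperplanes, and it needs a growth bound only for the intrinsic metric of the support set. In contrast with Theorem \ref{main_theorem}, the conclusion fails for general CAT(0) spaces (Remark \ref{distorted_remark}).

Section \ref{section_background} collects the definitions and known results that we use. Support sets are constructed in Section \ref{section_support}, and Theorem \ref{splitting_theorem} is proved in Section \ref{section_splitting}. These are combined in Section \ref{section_dimension} to give Theorem \ref{main_theorem} and its applications. Section \ref{section_flats}, which treats cube complexes, can be read directly after Section \ref{section_background}.

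\section{Background}\label{section_background}

We write $B(x,r)$ for the closed ball of radius $r$ about $x$. A subset of a metric space is \textit{$\epsilon$--separated} if any two of its points are at distance strictly greater than $\epsilon$. Finitely generated groups carry left-invariant word metrics.

\subsection{Coarse Embeddings and Amenable Groups}

\begin{definition}[Coarse Embedding]
A map $f$ between metric spaces is a \textit{coarse embedding} if there are non-decreasing \textit{control functions} $\rho_-,\rho_+\colon[0,\infty)\to[0,\infty)$, with $\rho_-(t)\to\infty$ as $t\to\infty$, such that for all $x,y$:
\[ \rho_-(d(x,y))\le d(f(x),f(y))\le \rho_+(d(x,y)). \]
\end{definition}

If the source is a finitely generated group, then $\rho_+$ can be taken to be linear. If in addition the target is geodesic and lies in a bounded neighborhood of the image, then $f$ is a quasi-isometry. A finitely generated group quasi-isometric to $\R^k$ is virtually $\Z^k$ (see \cite[Theorem 1.1]{Sha}).

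We use amenability through F{\o}lner's criterion: for all $L,\eta>0$ there is a non-empty finite set $A\subset G$ such that at most $\eta|A|$ elements of $G-A$ are within distance $L$ of $A$.

The \textit{rational homological dimension} $\hd(G)$ is the supremum of the integers $n$ such that $H_n(G;M)\ne0$ for some $\Q G$--module $M$.

\subsection{CAT(0) Spaces}

Our reference is \cite{BH}. Geodesics have unit speed, and products have the $\ell^2$ metric. The distance between two affinely parametrized geodesics in a CAT(0) space is a convex function, and ultralimits of CAT(0) spaces are CAT(0). The union of all geodesic lines parallel to a given line is convex. It is isometric to $\R\times Y$ for a convex subset $Y$, and the parallel lines are the sets $\R\times\{y\}$ \cite[Theorem II.2.14]{BH}.

For a complete CAT(0) space $X$, we let $\dim X$ denote its geometric dimension. The following characterization may be taken as the definition.

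\begin{theorem}[{\cite[Theorem A]{Kle}}]\label{kleiner_theorem}
For a complete CAT(0) space $X$, the number $\dim X$ is the supremum of the covering dimensions of compact subsets of $X$. It is also the supremum of the integers $k$ such that the singular homology group $H_k(U,V;\Z)$ is non-zero for some open sets $V\subset U\subset X$.
\end{theorem}

A product of $n$ complete metric trees has dimension at most $n$. For CAT(0) cube complexes and Euclidean buildings, geometric dimension is the usual dimension.

\begin{definition}[Extendible Set]
A subset $S$ of a CAT(0) space $X$ is \textit{extendible} if for all $x\in S$ and all $p\in X-\{x\}$, there is a geodesic ray from $p$ through $x$ whose part beyond $x$ lies in $S$.
\end{definition}

\begin{definition}[Uniformly Packed]
Let $N(R,\epsilon)$ be a finite-valued function of $R,\epsilon>0$. A metric space is \textit{$N$--packed} if every $\epsilon$--separated subset of diameter less than $R$ has at most $N(R,\epsilon)$ points. It is \textit{uniformly packed} if it is $N$--packed for some $N$.
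\end{definition}

\subsection{CAT(0) Cube Complexes}

Let $X$ be an $n$--dimensional CAT(0) cube complex, not necessarily locally finite. The combinatorial distance between two vertices is the number of hyperplanes separating them, and it is bi-Lipschitz to the CAT(0) distance. We need the following standard facts (see \cite{CS}).

\begin{itemize}
\item At most $n$ hyperplanes pairwise cross.
\item The smallest convex subcomplex containing a set of vertices is crossed by exactly those hyperplanes which separate two vertices of the set.
\item Given a vertex $x$ and a convex subcomplex $P$, there is a unique vertex $x'\in P$ nearest to $x$, called the \textit{gate} of $x$ in $P$. We have $d(x,y)=d(x,x')+d(x',y)$ for all vertices $y\in P$. A hyperplane separates $x$ from $x'$ if and only if it separates $x$ from $P$.
\item If the hyperplanes of a CAT(0) cube complex are partitioned into families so that hyperplanes in different families always cross, then the complex splits as a product, with one factor for each family \cite[Lemma 2.5]{CS}.
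\end{itemize}

\section{Support Sets of Top-Dimensional Cycles}\label{section_support}

\textbf{Throughout this section, $G$ is a finitely generated group with $\hd(G)=n$, where $1\le n<\infty$, and $f\colon G\to X$ is a coarse embedding in a complete CAT(0) space with $\dim X\le n$.} Amenability is not needed here. Singular homology is taken with rational coefficients, so $H_{n+1}(U,V)=0$ for all open sets $V\subset U\subset X$. Our goal is the following.

\begin{theorem}\label{support_theorem}
The space $X$ has dimension exactly $n$, and $f(G)$ is at finite Hausdorff distance from a uniformly packed extendible subset of $X$.
\end{theorem}

As $G$ is countable and unit balls in $X$ are uncountable, we may move each point $f(g)$ by at most $1$ and assume that $f$ is injective. Let $\rho_\pm$ be its control functions.

\subsection{Cycles in the Group}

A \textit{$k$--simplex} of $G$ is a tuple $(g_0,\dots,g_k)\in G^{k+1}$, and its boundary is given by the usual alternating sum. For a rational vector space $V$, a \textit{$V$--chain of scale $r$} is a possibly infinite formal sum of simplices of diameter at most $r$ with coefficients in $V$. The boundary of such a chain is well defined, since balls in $G$ are finite. The chains of all finite scales form a complex, whose homology is the coarse homology of $G$ \cite{Roe}.

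\begin{lemma}\label{cycle_lemma}
There is an $r$ with the following property. For every $s\ge r$, there are an $n$--dimensional $\Q$--cycle $z$ of scale $r$ and a finitely supported rational function $\phi$ on $n$--simplices, such that $\phi(z)=1$ and $\phi(\partial\tau)=0$ for every $(n+1)$--simplex $\tau$ of diameter at most $s$.
\end{lemma}

\begin{proof}
Choose a $\Q G$--module $M$ with $H_n(G;M)\ne0$, and let $V$ be its underlying vector space. Let $G$ act on the space $\Map(G,V)$ of all functions by $(g\psi)(x)=\psi(g^{-1}x)$. The map sending $m$ to the function $x\mapsto x^{-1}m$ embeds $M$ as a submodule of $\Map(G,V)$. The $(n+1)$st homology of $G$ with coefficients in the quotient module vanishes. By the long exact sequence, $H_n(G;\Map(G,V))\ne0$.

Finite rational chains form a free resolution $C_*$ of $\Q$ over $\Q G$. There are finitely many orbits of $k$--simplices of any given diameter. Hence the formula
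\[ \sigma\otimes\psi\ \longmapsto\ \sum_{g\in G}\psi(g)\,g^{-1}\sigma \]
identifies the coinvariants of $C_*\otimes\Map(G,V)$ with the complex of $V$--chains of finite scale. So there is an $n$--dimensional $V$--cycle $z'$, of some scale $r$, which bounds no chain of finite scale.

Fix $s\ge r$. Let $C^k$ be the space of finitely supported rational functions on $k$--simplices of diameter at most $s$, and let $\delta\colon C^n\to C^{n+1}$ be the coboundary map. A $k$--dimensional $V$--chain of scale $s$ is the same thing as a linear map $C^k\to V$. If $z'$ vanished on $\ker\delta$, then it would equal $w\circ\delta$ for some linear map $w\colon C^{n+1}\to V$, and we would have $z'=\partial w$. Thus $\phi(z')\ne0$ for some $\phi\in\ker\delta$. We obtain $z$ by applying to the coefficients of $z'$ a linear functional which sends $\phi(z')$ to $1$.
\end{proof}

\subsection{Cycles in the CAT(0) Space}

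Fix $r$ as in Lemma \ref{cycle_lemma}. To each simplex $\sigma=(g_0,\dots,g_k)$ of $G$ we associate a singular simplex $F\sigma$ in $X$. For $k=0$ it is the point $f(g_0)$. For $k>0$ it is the geodesic cone on $F(g_0,\dots,g_{k-1})$ with apex $f(g_k)$. The map $F$ commutes with taking faces. If $\sigma$ has diameter at most $r$, then the image of $F\sigma$ lies in $B(f(g_0),\rho_+(r))$.

Let $K\subset X$ be the union of the images of $F\sigma$ over all $n$--simplices $\sigma$ of diameter at most $r$.

\begin{lemma}\label{packed_lemma}
The set $K$ is closed and uniformly packed, and its closed bounded subsets are compact.
\end{lemma}

\begin{proof}
Since $f$ is a coarse embedding, the number of simplices $F\sigma$ as above which meet a given ball is bounded in terms of its radius. Each has compact image, so it remains to cover each image by a number of $\epsilon$--balls depending only on $\epsilon$. This follows by induction on the dimension of the simplex. Indeed, by convexity, if two points of the base of a geodesic cone are $\epsilon$--close then so are the two segments joining them to the apex, and these segments have length at most $2\rho_+(r)$.
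\end{proof}

Let $z$ be an $n$--dimensional $\Q$--cycle of scale $r$, and let $P\subset X$ be closed and bounded. Choose a finite subsum $z_0$ of $z$ which contains every term $\sigma$ for which $F\sigma$ meets $P$. Then $\partial Fz_0$ avoids $P$, and so $Fz_0$ represents a class
\[ [z]_P\in H_n(X,X-P). \]
This class does not depend on $z_0$, and it restricts to $[z]_{P'}$ for every closed subset $P'\subset P$.

\begin{definition}[Support Set]
The \textit{support set} of $z$ is $S(z)=\{x\in X : [z]_{\{x\}}\ne0\}$.
\end{definition}

Note that $S(z)\subset K$. Singular chains have compact image, so if $x\notin S(z)$ then $[z]_B=0$ for some ball $B$ of positive radius about $x$. In particular $S(z)$ is closed. The next two lemmas are versions of arguments in \cite{BKS} and \cite{Hua}. We give proofs, as our space is neither proper nor polyhedral.

\begin{lemma}\label{vanishing_lemma}
If $P$ is closed, bounded and disjoint from $S(z)$, then $[z]_P=0$.
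\end{lemma}

\begin{proof}
For closed sets $P_1$ and $P_2$ we have $H_{n+1}(X,X-(P_1\cap P_2))=0$. By the Mayer--Vietoris sequence, the map
\[ H_n(X,X-(P_1\cup P_2))\to H_n(X,X-P_1)\oplus H_n(X,X-P_2) \]
is injective. So the family of closed bounded sets on which $[z]$ vanishes is closed under finite unions. Cover the compact set $P\cap K$ by finitely many open balls whose closures are in this family. The rest of $P$ is closed and disjoint from $K$, so it is in the family as well.
\end{proof}

\begin{lemma}\label{extension_lemma}
The set $S(z)$ is extendible.
\end{lemma}

\begin{proof}
Let $x\in S(z)$, $p\ne x$ and $R>d(p,x)$. We first find $y\in S(z)$ with $d(p,y)=R$ and $x\in[p,y]$. For $0<\mu\le1$, let $\Phi_\mu(y)$ be the point of $[p,y]$ at distance $\mu\, d(p,y)$ from $p$. Set $\lambda=d(p,x)/R$, $B=B(p,R)$ and $P=\Phi_\lambda^{-1}(x)$. Thus $P$ is the set of points $y$ with $d(p,y)=R$ and $x\in[p,y]$.

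For $\lambda\le\mu\le1$, the maps $\Phi_\mu$ form a homotopy of maps of pairs $(X,X-B)\to(X,X-\{x\})$. Since $\Phi_1$ is the identity, $\Phi_\lambda$ sends $[z]_B$ to $[z]_{\{x\}}\ne0$. But $\Phi_\lambda$ factors through $(X,X-P)$. Hence $[z]_P\ne0$, and $P$ meets $S(z)$ by Lemma \ref{vanishing_lemma}.

Applying this repeatedly gives, for each $j$, a ray from $p$ through $x$ which is in $S(z)$ at every distance beyond $x$ that is a multiple of $2^{-j}$. Closed bounded subsets of $S(z)$ are compact. So a subsequence of these rays converges at every dyadic distance beyond $x$, and the limit is the required ray.
\end{proof}

\begin{proof}[Proof of Theorem \ref{support_theorem}]
Set $L=2\rho_+(r)+1$ and choose $s\ge r$ with $\rho_-(s)>3L$. Let $z$ and $\phi$ be given by Lemma \ref{cycle_lemma}, and define
\[ S=\bigcup_{g\in G}S(gz). \]
By Lemmas \ref{packed_lemma} and \ref{extension_lemma}, $S$ is uniformly packed and extendible. It lies in the open set $U=\{x: d(x,f(G))<L\}$, since $K$ does. Choose $a$ so that all vertices of simplices in the support of $\phi$ lie in $B(1,a)$. We will show that $S(gz)$ meets the ball $B=B(f(g),\rho_+(a)+L)$ for every $g\in G$. This proves the claim about Hausdorff distance. It also shows that $S$ is non-empty, so that $\dim X=n$ by Theorem \ref{kleiner_theorem}.

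Suppose $S(gz)\cap B=\emptyset$. Then $[gz]_B=0$ by Lemma \ref{vanishing_lemma}. Let $z_0$ be a finite subsum of $gz$ which defines this class. The translate $\phi_g(\sigma)=\phi(g^{-1}\sigma)$ is supported on simplices whose vertices are sent into $B$ by $f$. Hence $\phi_g(z_0)=\phi(z)=1$.

Since $H_{n+1}(X,U\cup(X-B))=0$, excision and the exact sequence of a triple show that $H_n(U,U-B)\to H_n(X,X-B)$ is injective. So $Fz_0$ is trivial in $H_n(U,U-B)$. This group can be computed with singular simplices of diameter at most $L$ \cite[Proposition 2.21]{Hat}, and $Fz_0$ is made of such simplices. Thus
\[ Fz_0=\partial\alpha+\beta, \]
where $\alpha$ is a chain in $U$, $\beta$ is a chain in $U-B$, and all their simplices have diameter at most $L$.

Choose a map $\pi\colon U\to G$ with $\pi\circ f=\mathrm{id}$ and $d(x,f(\pi(x)))<L$ for all $x\in U$. Applying $\pi$ to the vertices of singular simplices defines a chain map $\Pi$ to the finite chains of $G$, and $\Pi Fz_0=z_0$. By the choice of $s$, the chain $\Pi\alpha$ has scale $s$, so $\phi_g(\partial\Pi\alpha)=0$. For $x\in U-B$ we have $d(f(\pi(x)),f(g))>\rho_+(a)$, and so $d(\pi(x),g)>a$. Therefore $\phi_g(\Pi\beta)=0$. We conclude that $\phi_g(z_0)=0$, a contradiction.
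\end{proof}

\section{Amenability and Extendible Sets}\label{section_splitting}

\textbf{In this section, $G$ is a finitely generated amenable group.}

\begin{theorem}\label{splitting_theorem}
Let $f\colon G\to X$ be a coarse embedding in a CAT(0) space. If $f(G)$ is at finite Hausdorff distance from a uniformly packed extendible subset of $X$, then $G$ is virtually abelian.
\end{theorem}

After moving $f$ a bounded distance, we may assume that it takes values in the extendible subset. Fix control functions $\rho_\pm$ for $f$, a function $N$ for which the subset is $N$--packed, and a constant $D$ such that each of its points is within distance $D$ of $f(G)$. These data stay the same during the whole argument, while the space and the map are improved.

\begin{definition}[Model]
A \textit{model of rank $k$} is a triple $(Y,T,f)$ such that:
\begin{enumerate}
\item $Y$ is a CAT(0) space and $T\subset Y$ is extendible.
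\item The space $S=\R^k\times T$ is $N$--packed.
\item $f\colon G\to S$ is a coarse embedding with control functions $\rho_\pm$, and every point of $S$ is within distance $D$ of $f(G)$.
\end{enumerate}
A path in $S$ is \textit{horizontal} if its $\R^k$ coordinate is constant.
\end{definition}

The hypothesis of the theorem gives a model of rank $0$. The following lemma contains our only use of amenability. It finds large balls in a model which are almost filled by almost parallel segments.

\begin{lemma}\label{parallel_lemma}
Let $(Y,T,f)$ be a model of rank $k$ in which $T$ has more than one point. For every positive integer $m\ge D$, there are $g\in G$ and a family $\mathcal{C}$ of horizontal geodesic segments $c\colon[-m,m]\to S$ such that:
\begin{description}
\item[A.] Every point of $S\cap B(f(g),m)$ is within distance $1/m$ of $c(0)$ for some $c\in\mathcal{C}$.
\item[B.] For all $c,c'\in\mathcal{C}$ and $|t|\le m$, we have $|d(c(t),c'(t))-d(c(0),c'(0))|\le 1/m$.
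\end{description}
\end{lemma}

\begin{proof}
Fix $p\in T$. For each $y\in T$, choose a ray $\gamma_y$ from $p$ through $y$ whose part beyond $y$ lies in $T$. For $y=p$, such a ray is obtained by prolonging the segment from another point of $T$ to $p$. For $x=(u,y)\in S$, define a horizontal ray in $S$ starting at $x$ by
\[ c_x(t)=\big(u,\gamma_y(d(p,y)+t)\big),\qquad t\ge0. \]
For $x,x'\in S$, write $d_t(x,x')=d(c_x(t),c_{x'}(t))$. We claim that $d_t(x,x')$ is non-decreasing in $t$. Let $y,y'$ be the coordinates of $x,x'$ in $T$, and suppose $a=d(p,y)\le b=d(p,y')$. The function $d(\gamma_y(a+t),\gamma_{y'}(b+t))$ is convex on $[-a,\infty)$. It is everywhere at least $b-a$, with equality at $t=-a$. So it is non-decreasing, and the claim follows.

We now choose constants. Set $\epsilon=1/m$, $R=2m+3$, $M_1=N(2m+1,\epsilon)$ and $M_2=N(2R+1,\epsilon)$. Choose $M_3$ so that each point of $S$ lies in $B(f(g),m+1)$ for at most $M_3$ elements $g\in G$. Choose a positive integer $J$ and $\eta>0$ with
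\begin{equation}\label{constants_equation}
M_3\Big(M_1\eta+\frac{RM_1M_2}{J\epsilon}\Big)<1.
\end{equation}
Choose $L$ with $\rho_-(L)>2mJ+2m$, and let $A\subset G$ be a F{\o}lner set for $L$ and $\eta$. Define
\[ \Omega=\bigcup_{g\in A}S\cap B(f(g),m). \]
Let $E$ be an $\epsilon$--separated subset of $\Omega$ of largest possible cardinality. Then $|E|\le M_1|A|$. By the claim, $E_t=\{c_x(t):x\in E\}$ is $\epsilon$--separated and has $|E|$ points for each $t\ge0$.

We first find a period of time during which few distances increase. The function
\[ \Psi(t)=\sum_{(x,x')\in E\times E}\max\{0,R-d_t(x,x')\} \]
is non-negative and non-increasing, and $\Psi(0)\le RM_2|E|$. Divide $[0,2mJ]$ into $J$ intervals of length $2m$. On one of them, say $[t_0-m,t_0+m]$, the function $\Psi$ drops by at most $RM_1M_2|A|/J$. Call a pair $(x,x')\in E\times E$ \textit{bad} if
\[ d_{t_0}(x,x')\le 2m+2\quad\text{and}\quad d_{t_0+m}(x,x')-d_{t_0-m}(x,x')>\epsilon. \]
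A bad pair satisfies $R-d_{t_0-m}(x,x')\ge1\ge\epsilon$, so it contributes at least $\epsilon$ to the drop. Let $Z_1$ be the set of points $c_x(t_0)$ such that $(x,x')$ is bad for some $x'$. Then
\[ |Z_1|\le\frac{RM_1M_2}{J\epsilon}|A|. \]

Next we show that $E_{t_0}$ is $\epsilon$--dense in most of $\Omega$. Since $D\le m$, a point of $E_{t_0}-\Omega$ lies in $B(f(h),m)$ for some $h\in G-A$. This point is within distance $2mJ$ of $\Omega$. Thus $d(f(h),f(A))\le 2mJ+2m$, and $h$ is within distance $L$ of $A$. There are at most $\eta|A|$ such elements $h$, so $|E_{t_0}-\Omega|\le M_1\eta|A|$. Enlarge $E_{t_0}\cap\Omega$ to a maximal $\epsilon$--separated subset of $\Omega$ by adding a set $Z_2$. The enlarged set has at most $|E|=|E_{t_0}|$ points. Hence
\[ |Z_2|\le|E_{t_0}-\Omega|\le M_1\eta|A|, \]
and every point of $\Omega$ is within distance $\epsilon$ of $E_{t_0}\cup Z_2$.

By (\ref{constants_equation}), $M_3|Z_1\cup Z_2|<|A|$. So there is $g\in A$ such that $B(f(g),m+1)$ is disjoint from $Z_1\cup Z_2$. Let $\mathcal{C}$ consist of the segments $t\mapsto c_x(t_0+t)$, for those $x\in E$ with $c_x(t_0)\in B(f(g),m+1)$. Property A holds because this ball misses $Z_2$. Property B holds because it misses $Z_1$ and each $d_t(x,x')$ is monotone in $t$.
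\end{proof}

\begin{lemma}\label{rank_lemma}
If there is a model $(Y,T,f)$ of rank $k$ in which $T$ has more than one point, then there is a model of rank $k+1$.
\end{lemma}

\begin{proof}
For each positive integer $m\ge D$, let $g_m$ and $\mathcal{C}_m$ be given by Lemma \ref{parallel_lemma}, and write $f(g_m)=(u_m,y_m)$. Translating the $\R^k$ coordinate by $-u_m$, we regard $\mathcal{C}_m$ and the map $f_m(h)=f(g_mh)$ as being based at $f_m(1)=(0,y_m)$.

Fix a non-principal ultrafilter $\omega$. Let $Y_\omega$ be the ultralimit, without rescaling, of the pointed spaces $(Y,y_m)$. Let $T_\omega\subset Y_\omega$ be the set of points represented by sequences in $T$. The ultralimit of $S$ is $S_\omega=\R^k\times T_\omega$, and the maps $f_m$ converge to a map $f_\omega\colon G\to S_\omega$.

We check that $(Y_\omega,T_\omega,f_\omega)$ is a model of rank $k$. The set $T_\omega$ is extendible because limits of rays are rays. A finite $\epsilon$--separated set of diameter less than $R$ is defined by strict inequalities, so any such set in $S_\omega$ gives one of the same size in $S$. Hence $S_\omega$ is $N$--packed. The map $f_\omega$ has control functions $\rho_\pm$. Finally, let $(x_m)$ represent a point $x\in S_\omega$, and choose $h_m\in G$ with $d(x_m,f_m(h_m))\le D$. The elements $h_m$ lie in a finite set, so $\omega$--almost all of them equal a single element $h$. Then $d(x,f_\omega(h))\le D$.

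Let $y\in T_\omega$. By property A, we can choose segments $c_m\in\mathcal{C}_m$, for $\omega$--almost all $m$, whose midpoints converge to $(0,y)$. Their limit is a horizontal geodesic line in $S_\omega$. This gives a line $\ell_y\subset T_\omega$ with $\ell_y(0)=y$. By property B, $d(\ell_y(t),\ell_{y'}(t))=d(y,y')$ for all $y,y'\in T_\omega$ and $t\in\R$. Thus $T_\omega$ is a union of parallel lines. The union of all lines in $Y_\omega$ parallel to these is a convex subset $\R\times Y'$, and $T_\omega=\R\times T'$ for some $T'\subset Y'$.

It remains to see that $T'$ is extendible in $Y'$. Let $y\in T'$ and $p\in Y'-\{y\}$. There is a ray from $(0,p)$ through $(0,y)$ whose part beyond $(0,y)$ lies in $T_\omega$. This ray lies in $\R\times Y'$, so its $\R$ coordinate is an affine function. That function vanishes at two points, so the ray lies in $\{0\}\times Y'$. Therefore $(Y',T',f_\omega)$ is a model of rank $k+1$.
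\end{proof}

\begin{proof}[Proof of Theorem \ref{splitting_theorem}]
The standard basis of $\R^k$ is $1$--separated and has diameter less than $2$. So every model has rank at most $N(2,1)$. Take a model of maximal rank $k$. By Lemma \ref{rank_lemma}, $T$ is a single point. Then $f\colon G\to\R^k$ is a coarse embedding with coarsely dense image, and hence is a quasi-isometry. It follows that $G$ is virtually $\Z^k$.
\end{proof}

\section{Embedding Dimension of Amenable Groups}\label{section_dimension}

\begin{theorem}\label{main_theorem}
Let $G$ be a finitely generated amenable group with $\hd(G)=n$, where $1\le n<\infty$. Suppose $G$ coarsely embeds in a complete CAT(0) space $X$. Then $\dim X\ge n$, and if $\dim X=n$ then $G$ is virtually $\Z^n$.
\end{theorem}

\begin{proof}
Suppose $\dim X\le n$. By Theorem \ref{support_theorem}, $\dim X=n$ and the hypothesis of Theorem \ref{splitting_theorem} holds. So $G$ is virtually $\Z^k$ for some $k$, and $k=\hd(G)=n$.
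\end{proof}

\begin{corollary}\label{hirsch_corollary}
Let $G$ be a finitely generated elementary amenable group of Hirsch length $h$, where $1\le h<\infty$. The least dimension of a complete CAT(0) space in which $G$ coarsely embeds is $h$ if $G$ is virtually abelian, and is $h+1$ otherwise. In both cases this dimension is attained by a product of trees.
\end{corollary}

\begin{proof}
By Hillman--Linnell \cite{HL}, $G$ has a locally finite normal subgroup whose quotient $\bar G$ is virtually solvable of Hirsch length $h$. By Stammbach \cite{Sta}, the rational homological dimension of a solvable group is its Hirsch length. This dimension is unchanged on passing to a subgroup of finite index, or to the quotient by a locally finite normal subgroup. So $\hd(G)=h$, and the lower bounds follow from Theorem \ref{main_theorem}.

If $G$ is virtually abelian, it is quasi-isometric to a product of $h$ lines. In general, we use three results of Dranishnikov--Smith \cite{DS}: the asymptotic dimension of a solvable group is at most its Hirsch length, that of a countable locally finite group is zero, and asymptotic dimension is subadditive in extensions. They show that $G$ has asymptotic dimension at most $h$. By \cite{Dra}, $G$ coarsely embeds in a product of $h+1$ trees.
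\end{proof}

\begin{corollary}\label{sol_corollary}
The least number of metric trees whose product contains a quasi-isometrically embedded copy of Sol is $4$. For $BS(1,m)$ with $m\ge2$, it is $3$.
\end{corollary}

\begin{proof}
Sol is quasi-isometric to a polycyclic group of Hirsch length $3$, and $BS(1,m)$ has Hirsch length $2$. Neither group is virtually abelian, so Corollary \ref{hirsch_corollary} gives the lower bounds. The upper bounds are known. Sol quasi-isometrically embeds in $\mathbb{H}^2\times\mathbb{H}^2$ (see \cite[Section 5]{MS}), $BS(1,m)$ quasi-isometrically embeds in the product of $\mathbb{H}^2$ and a tree (see \cite{BSSW}), and $\mathbb{H}^2$ quasi-isometrically embeds in a product of two trees \cite{BDS}.
\end{proof}

\begin{remark}
The lower bounds pass to overgroups. For example, let $m\ge3$. The group $SL_m(\Z)$ contains a nilpotent subgroup of Hirsch length $m(m-1)/2$ which is not virtually abelian. So $SL_m(\Z)$ does not coarsely embed in any complete CAT(0) space whose dimension is $m(m-1)/2$, the virtual cohomological dimension of the group.
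\end{remark}

\section{Coarse Flats in CAT(0) Cube Complexes}\label{section_flats}

\textbf{From now on, $X$ is a CAT(0) cube complex of dimension $n\ge1$, and distances between vertices are combinatorial.} A \textit{box} is a convex subcomplex isomorphic to a product of $n$ closed subintervals of $\R$, each of positive length and with integer or infinite endpoints.

\begin{theorem}\label{flat_theorem}
Every coarse embedding $f\colon\Z^n\to X$ is a quasi-isometric embedding, and its image is at finite Hausdorff distance from a finite union of boxes.
\end{theorem}

Together with Theorem \ref{main_theorem}, this gives a full description of the borderline case.

\begin{corollary}
Let $G$ be a finitely generated amenable group with $\hd(G)=n$, and let $f\colon G\to X$ be a coarse embedding. Then $G$ is virtually $\Z^n$, the map $f$ is a quasi-isometric embedding, and $f(G)$ is at finite Hausdorff distance from a finite union of boxes.
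\end{corollary}

\subsection{Subcomplexes Without Free Faces}

Let $S$ be a union of $n$--cubes of $X$. We say $S$ has \textit{no free faces} if each $(n-1)$--cube of $S$ lies in at least two $n$--cubes of $S$. Two $n$--cubes of $S$ are \textit{adjacent} if they share an $(n-1)$--face. The \textit{gallery distance} is the path metric defined by adjacency, and it may be infinite.

\begin{proposition}\label{box_proposition}
Let $S$ be a non-empty union of $n$--cubes with no free faces. Suppose there is a constant $A$ with the following property: for every finite set $\mathcal{F}$ of $n$--cubes of $S$ and all sufficiently large $r$, at most $Ar^n$ of the $n$--cubes of $S$ are within gallery distance $r$ of $\mathcal{F}$. Then $S$ is a finite union of boxes.
\end{proposition}

Fix $S$ as in the proposition and a vertex $p\in X$. For a hyperplane $H$, let $H^-$ be the open half-space containing $p$ and $H^+$ the other one. Write $H<K$ if $K\subset H^+$. This is a partial order. Two hyperplanes which do not cross and have a common upper bound are comparable. If $H<K<H'$, then every hyperplane crossing both $H$ and $H'$ crosses $K$.

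Let $C$ be an $n$--cube of $S$ crossed by $H$, and let $Q$ be the $(n-1)$--face of $C$ which lies in $H^+$. There is another $n$--cube $C'$ of $S$ containing $Q$. It is crossed by the $n-1$ hyperplanes which cross $Q$ and by one more hyperplane $H'\ne H$. Since $X$ has dimension $n$, $H'$ does not cross $H$. Hence $H<H'$, and $Q$ lies in $(H')^-$. We can repeat this step with $(C',H')$ in place of $(C,H)$.

\begin{definition}[Strip]
A \textit{strip from $(C,H)$} is an infinite sequence of pairs $(C_j,K_j)$, with $(C_0,K_0)=(C,H)$, in which each pair is obtained from the previous one as above. Two strips are \textit{equivalent} if their sequences of hyperplanes $K_0<K_1<\cdots$ agree after finitely many terms are discarded from each.
\end{definition}

Each $K_j$ crosses the $n-1$ hyperplanes of $C$ other than $H$. Moreover, there is an edge path which crosses $K_0,K_1,\dots$ in order and crosses nothing else. So the hyperplanes $K$ with $K_i<K<K_j$ are exactly $K_{i+1},\dots,K_{j-1}$. It follows that two strips with infinitely many of the hyperplanes $K_j$ in common are equivalent.

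\begin{lemma}\label{strip_lemma}
There are at most $n^{n+1}A$ equivalence classes of strips.
\end{lemma}

\begin{proof}
Let $C$ be an $n$--cube of $S$ with hyperplanes $H_1,\dots,H_n$, and let $r$ be a positive integer. We first show that $H_1$ crosses at least $r^{n-1}$ of the $n$--cubes of $S$ within gallery distance $(n-1)r$ of $C$. Start with $C$. For $i=2,\dots,n$ in turn, replace each cube $C'$ obtained so far by the first $r$ cubes of a strip from $(C',H_i)$. This makes sense because $C'$ is still crossed by $H_1$ and by $H_i,\dots,H_n$. Two sequences of choices which first differ at step $i$ lead to final cubes crossed by two different hyperplanes of a single strip. These hyperplanes are disjoint, so the final cubes are distinct.

Now take $q$ pairwise inequivalent strips. After discarding initial terms, their sequences of hyperplanes are disjoint. Let $\mathcal{F}$ be the set of their initial cubes. The first $r$ terms of these strips give $qr$ distinct hyperplanes. Each of these crosses at least $r^{n-1}$ of the $n$--cubes within gallery distance $nr$ of $\mathcal{F}$, and each $n$--cube is crossed by only $n$ hyperplanes. For large $r$ we get $qr^n/n\le A(nr)^n$.
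\end{proof}

For each $n$--cube $C$ of $S$, order its hyperplanes as $H_1(C),\dots,H_n(C)$ and choose a strip from each pair $(C,H_i(C))$. The \textit{type} of $C$ is the resulting $n$--tuple of equivalence classes. By Lemma \ref{strip_lemma}, there are finitely many types.

\begin{lemma}\label{type_lemma}
The $n$--cubes of $S$ of any given type lie in a common box.
\end{lemma}

\begin{proof}
Let $C$ and $C'$ have the given type. For each $j$, the two strips in direction $j$ share a hyperplane $K_j$ which is greater than both $H_j(C)$ and $H_j(C')$. It crosses $H_i(C)$ and $H_i(C')$ for all $i\ne j$.

We claim that $H_i(C)$ crosses $H_j(C')$ whenever $i\ne j$. The hyperplane $K_j$ lies in $H_j(C')^+$ and crosses $H_i(C)$, so $H_i(C)$ meets $H_j(C')^+$. If $H_i(C)$ did not cross $H_j(C')$, we would therefore have $H_j(C')<H_i(C)$. The same argument with $K_i$ would give $H_i(C)<H_j(C')$. This proves the claim.

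Let $\mathcal{A}_i$ be the set of hyperplanes $H_i(C)$, as $C$ ranges over the cubes of the given type. By the claim and the bound on dimension, no two elements of $\mathcal{A}_i$ cross. Any two have a common upper bound, so $\mathcal{A}_i$ is totally ordered. Let $\mathcal{B}_i$ consist of the elements of $\mathcal{A}_i$ together with all hyperplanes lying between two of them in the order $<$. For $i\ne j$, every element of $\mathcal{B}_i$ crosses every element of $\mathcal{B}_j$. As before, it follows that each $\mathcal{B}_i$ is totally ordered.

Let $O$ be the smallest convex subcomplex containing all cubes of the given type. It is crossed by every element of each $\mathcal{B}_i$. Conversely, suppose $H$ crosses $O$ and lies in no $\mathcal{A}_i$. Then there are cubes $C\subset H^-$ and $C'\subset H^+$ of the given type. By the bound on dimension, $H$ is disjoint from some $H_i(C)$ and from some $H_j(C')$. These two hyperplanes are separated by $H$, so $i=j$ and they are comparable. Since $H_i(C)\subset H^-$ and $H_i(C')\subset H^+$, we must have $H_i(C)<H<H_i(C')$. Thus $H\in\mathcal{B}_i$.

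Hence $O$ is a product with one factor for each $\mathcal{B}_i$. The hyperplanes of a factor are totally ordered, so the factor is a segment or a ray.
\end{proof}

\begin{proof}[Proof of Proposition \ref{box_proposition}]
By Lemmas \ref{strip_lemma} and \ref{type_lemma}, $S$ is covered by finitely many boxes $O_1,\dots,O_l$. Fix one of them, $O=I_1\times\dots\times I_n$. Each non-empty intersection $O\cap O_j$ is a convex subcomplex of $O$, so it is a product of possibly degenerate subintervals. Cut each $I_i$ at the endpoints of all these subintervals. This divides $O$ into finitely many boxes $P$, with the property that any $O_j$ which meets the interior of $P$ contains $P$. Here the interior is taken in $\R^n$.

Let $Q$ be an $(n-1)$--cube which meets the interior of $P$. Any $O_j$ containing $Q$ contains the two $n$--cubes of $P$ adjacent along $Q$, and it has no other $n$--cube containing $Q$. So these two are the only possible $n$--cubes of $S$ containing $Q$. As $S$ has no free faces, it contains both of them or neither. Any two $n$--cubes of $P$ are joined by a gallery in $P$, so $S$ contains all of the $n$--cubes of $P$ or none. Thus $S$ is the union of some of the finitely many boxes $P$.
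\end{proof}

\subsection{Distortion of Coarse Flats}

\begin{proof}[Proof of Theorem \ref{flat_theorem}]
We may assume that $f$ takes values in the vertices of $X$. In this proof, ``bounded'' means bounded in terms of $n$ and the control functions of $f$.

For each cube $Q$ of the standard cubulation of $\R^n$, let $\Hull(Q)$ be the smallest convex subcomplex of $X$ containing the images of the vertices of $Q$. It is contractible. It is crossed by a bounded number of hyperplanes, and so has a bounded number of cubes. By induction on skeleta, $f$ extends to a cellular map $\bar f\colon\R^n\to X$ with $\bar f(Q)\subset\Hull(Q)$ for all $Q$. Each vertex of $X$ lies in a bounded number of hulls. So the union $Y$ of the hulls has bounded degree, and $\bar f\colon\R^n\to Y$ is proper. The image of the mod $2$ fundamental cycle of $\R^n$ is a locally finite cellular $n$--cycle in $Y$. Let $S$ be the union of its $n$--cubes. Each $(n-1)$--cube lies in an even number of them, so $S$ has no free faces.

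Define $h\colon Y\to\R^n$ by sending each vertex $y$ to a vertex of some cube $Q$ with $y\in\Hull(Q)$, and extending multi-affinely over cubes. For vertices $y$ of $Y$, the distance $d(y,f(h(y)))$ is bounded. Consequently $h$ is bounded-to-one on vertices, and $d(h(y),h(y'))$ can be bounded in terms of $d(y,y')$ and the control functions. The map $h\circ\bar f$ is at bounded distance from the identity, so it is properly homotopic to the identity. Hence $h$ sends our cycle to the fundamental class of $\R^n$ in locally finite homology, and $h(S)=\R^n$. It follows that $S$ is at finite Hausdorff distance from $f(\Z^n)$.

Let $\mathcal{F}$ be a finite set of $n$--cubes of $S$. The map $h$ sends the cubes within gallery distance $r$ of $\mathcal{F}$ into a ball of radius $A_0r+b$, where $A_0$ is bounded and only $b$ depends on $\mathcal{F}$. Since $h$ is bounded-to-one on vertices and $Y$ has bounded degree, the growth hypothesis of Proposition \ref{box_proposition} holds. So $S$ is a finite union of boxes.

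Let $\Delta$ be the largest distance between two of these boxes. Let $x\in P$ and $y\in P'$ be vertices of two of them. Let $x'$ be the gate of $x$ in $P'$, and let $x''$ be the gate of $x'$ in $P$. Then
\[ d(x,y)=d(x,x'')+d(x'',x')+d(x',y). \]
A hyperplane separating $x'$ from $x''$ separates $x'$ from $P$. In particular it separates $x$ from $x'$, and so it separates $x$ from $P'$. It therefore separates $P$ from $P'$, and $d(x'',x')\le\Delta$. Now $x$ is joined to $x''$ by a geodesic in $P$, and $x'$ is joined to $y$ by a geodesic in $P'$. Applying $h$ along these geodesics gives
\[ d(h(x),h(y))\le\lambda\, d(x,y)+\lambda \]
for a constant $\lambda$ independent of $x$ and $y$. Given $u,v\in\Z^n$, we apply this to vertices $x,y\in S$ at bounded distance from $f(u)$ and $f(v)$. We find that $d(u,v)$ is at most a linear function of $d(f(u),f(v))$. The reverse inequality holds for every coarse embedding of $\Z^n$.
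\end{proof}

\begin{remark}\label{distorted_remark}
There is a complete $2$--dimensional CAT(0) space containing a distorted coarse plane. Set $w(y)=\min\{y,\sqrt y\}$ for $y\ge0$ and $w(y)=0$ for $y<0$. The region $W=\{(x,y): y\ge0,\ |x|\le w(y)\}$ is closed and convex. Gluing two copies of $\R^2$ along $W$ gives a complete $2$--dimensional CAT(0) space $Z$ \cite[Theorem II.11.1]{BH}. Let $\Sigma$ be the complement in $Z$ of the interior of $W$, with its path metric.

The shear $(x,y)\mapsto(x+\operatorname{sgn}(x)w(y),y)$ shows that each of the two halves of $\Sigma$ is bi-Lipschitz to a plane slit along a ray, and hence to a half-plane. So $\Sigma$ is bi-Lipschitz to $\R^2$. A geodesic of $Z$ between points of $\Sigma$ leaves $\Sigma$ along at most one chord of $W$. Since $w$ is $1$--Lipschitz and tends to infinity, the endpoints of a chord are joined by an arc of $\partial W$ whose length is bounded in terms of the length of the chord. Thus $\Sigma\to Z$ is a coarse embedding. However, for $y\ge1$ the points $(\pm\sqrt y,y)$ are at distance $2\sqrt y$ in $Z$ and at distance at least $2y$ in $\Sigma$.
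\end{remark}

\begin{thebibliography}{BSSW15}

\bibitem[AB98]{AB} S. Adams and W. Ballmann, \textit{Amenable isometry groups of Hadamard spaces}, Math. Ann. \textbf{312} (1998), 183--195.

\bibitem[AH14]{AH} M. Anderegg and P. Henry, \textit{Actions of amenable equivalence relations on CAT(0) fields}, Ergodic Theory Dynam. Systems \textbf{34} (2014), 21--54.

\bibitem[Ave70]{Ave} A. Avez, \textit{Vari\'et\'es riemanniennes sans points focaux}, C. R. Acad. Sci. Paris S\'er. A-B \textbf{270} (1970), A188--A191.

\bibitem[BBP26a]{BBP1} S. Bader, O. Bensaid and H. Petyt, \textit{Quasiisometric embeddings between right-angled Artin groups: rigidity}, arXiv:2605.12300.

\bibitem[BBP26b]{BBP2} S. Bader, O. Bensaid and H. Petyt, \textit{Quasiisometric embeddings of right-angled Artin groups into products}, arXiv:2610.37824.

\bibitem[BDS07]{BDS} S. Buyalo, A. Dranishnikov and V. Schroeder, \textit{Embedding of hyperbolic groups into products of binary trees}, Invent. Math. \textbf{169} (2007), 153--192.

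\bibitem[BGT26]{BGT} O. Bensaid, A. Genevois and R. Tessera, \textit{Coarse separation and splittings in right-angled Artin groups I: applications to coarse embeddings}, arXiv:2603.24706.

\bibitem[BH99]{BH} M. Bridson and A. Haefliger, \textit{Metric spaces of non-positive curvature}, Grundlehren Math. Wiss. 319, Springer, 1999.

\bibitem[BKS16]{BKS} M. Bestvina, B. Kleiner and M. Sageev, \textit{Quasiflats in CAT(0) 2-complexes}, Algebr. Geom. Topol. \textbf{16} (2016), 2663--2676.

\bibitem[BL08]{BL} S. Buyalo and N. Lebedeva, \textit{Dimensions of locally and asymptotically self-similar spaces}, St. Petersburg Math. J. \textbf{19} (2008), 45--65.

\bibitem[BSSW15]{BSSW} A. Bendikov, L. Saloff-Coste, M. Salvatori and W. Woess, \textit{Brownian motion on treebolic space: escape to infinity}, Rev. Mat. Iberoam. \textbf{31} (2015), 935--976.

\bibitem[CS11]{CS} P.-E. Caprace and M. Sageev, \textit{Rank rigidity for CAT(0) cube complexes}, Geom. Funct. Anal. \textbf{21} (2011), 851--891.

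\bibitem[Dra03]{Dra} A. Dranishnikov, \textit{On hypersphericity of manifolds with finite asymptotic dimension}, Trans. Amer. Math. Soc. \textbf{355} (2003), 155--167.

\bibitem[DS06]{DS} A. Dranishnikov and J. Smith, \textit{Asymptotic dimension of discrete groups}, Fund. Math. \textbf{189} (2006), 27--34.

\bibitem[FH36]{FH} H. Freudenthal and W. Hurewicz, \textit{Dehnungen, Verk\"urzungen, Isometrien}, Fund. Math. \textbf{26} (1936), 120--122.

\bibitem[Hat02]{Hat} A. Hatcher, \textit{Algebraic topology}, Cambridge University Press, 2002.

\bibitem[HL92]{HL} J. Hillman and P. Linnell, \textit{Elementary amenable groups of finite Hirsch length are locally-finite by virtually-solvable}, J. Austral. Math. Soc. Ser. A \textbf{52} (1992), 237--241.

\bibitem[HMT25]{HMT} D. Hume, J. Mackay and R. Tessera, \textit{Asymptotic dimension for covers with controlled growth}, J. Lond. Math. Soc. (2025).

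\bibitem[HS13]{HuSi} D. Hume and A. Sisto, \textit{Embedding universal covers of graph manifolds in products of trees}, Proc. Amer. Math. Soc. \textbf{141} (2013), 3337--3340.

\bibitem[HS26]{HaSi} M. Hagen and A. Sisto, \textit{Coarse embeddings of products of trees as quasi-isometry invariants}, arXiv:2607.08356.

\bibitem[Hua17]{Hua} J. Huang, \textit{Top-dimensional quasiflats in CAT(0) cube complexes}, Geom. Topol. \textbf{21} (2017), 2281--2352.

\bibitem[Kle99]{Kle} B. Kleiner, \textit{The local structure of length spaces with curvature bounded above}, Math. Z. \textbf{231} (1999), 409--456.

\bibitem[MS13]{MS} J. Mackay and A. Sisto, \textit{Embedding relatively hyperbolic groups in products of trees}, Algebr. Geom. Topol. \textbf{13} (2013), 2261--2282.

\bibitem[Pau01]{Pau} S. Pauls, \textit{The large scale geometry of nilpotent Lie groups}, Comm. Anal. Geom. \textbf{9} (2001), 951--982.

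\bibitem[Roe03]{Roe} J. Roe, \textit{Lectures on coarse geometry}, University Lecture Series 31, Amer. Math. Soc., 2003.

\bibitem[Sau06]{Sau} R. Sauer, \textit{Homological invariants and quasi-isometry}, Geom. Funct. Anal. \textbf{16} (2006), 476--515.

\bibitem[Sha04]{Sha} Y. Shalom, \textit{Harmonic analysis, cohomology, and the large-scale geometry of amenable groups}, Acta Math. \textbf{192} (2004), 119--185.

\bibitem[Sta70]{Sta} U. Stammbach, \textit{On the weak homological dimension of the group algebra of solvable groups}, J. London Math. Soc. (2) \textbf{2} (1970), 567--570.

\bibitem[Zim83]{Zim} R. Zimmer, \textit{Curvature of leaves in amenable foliations}, Amer. J. Math. \textbf{105} (1983), 1011--1022.

\end{thebibliography}

\end{document}
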